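\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Subquadratic harmonic functions on \\ stationary random graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
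Let $(G,\rho)$ be a stationary random graph whose lower volume growth exponent $s=\liminf_{r\to\infty}\log|B^G_\rho(r)|/\log r$ is finite. With no moment assumption, we show that almost surely every harmonic function of sublinear growth is constant, and that the growth exponents $\alpha_1,\dots,\alpha_m$ of any harmonic functions that are linearly independent modulo constants satisfy
\[
\sum_{i=1}^m(2-\alpha_i)\le s\,.
\]
In particular, the harmonic functions of linear growth form a space of dimension at most $s+1$. Every sequence of exponents in $[1,2]$ that gives equality is realized by some graph. Consequently, Kleiner's finite-dimensionality theorem holds for stationary random graphs below quadratic growth, and fails at quadratic growth.

We also show that on every graph of polynomial growth, stationary or not, the random walk is at most diffusive in logarithmic average. The averaging cannot be removed even for stationary random subgraphs of $\Z^3$, where the mean square intrinsic displacement can be of order $t\log t$ at infinitely many times. This answers a question of Ganguly, Lee, and Peres.
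\end{abstract}

\tableofcontents

\section{Introduction}

A harmonic function of subquadratic growth on $\Z^d$ is affine. Much of this rigidity survives in other spaces of polynomial volume growth. Colding and Minicozzi \cite{CM97} proved that on a manifold of non-negative Ricci curvature, the harmonic functions of any fixed polynomial growth form a finite-dimensional space, and Kleiner \cite{Kle10} did the same for groups of polynomial growth. If the volume grows like $r^s$, the optimal dimension bound for linear growth is $s+1$. This is due to Li and Tam \cite{LT89} for non-negative Ricci curvature. Eberhard and Manners \cite{EM26} recently proved it for Lipschitz harmonic functions on vertex-transitive graphs.

We study these questions for graphs that are homogeneous only in law. Graphs are simple, connected, locally finite and, unless we say otherwise, infinite. We write $d_G$ for the graph metric, $B^G_x(r)$ for the closed ball, and $\mu_G(S)=\sum_{x\in S}\deg_G(x)$. The simple random walk is $\{X_n\}$, and $p_n$ is its $n$-step kernel. The symbols $\Pr_x$ and $\E_x$ refer to the walk started at $x$ in a fixed graph.

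\begin{definition}
A random rooted graph $(G,\rho)$ is \emph{stationary} if moving the root by one step of the random walk preserves its law.
\end{definition}

Benjamini, Duminil-Copin, Kozma, and Yadin \cite{BDCKY15} showed that a stationary random graph of annealed polynomial growth has no non-constant harmonic function with $h(x)=o(d_G(\rho,x))$, provided that the walk is at most diffusive. Ganguly, Lee, and Peres removed the proviso.

\begin{theorem}[\cite{GLP17}]\label{thm:GLP}
If $(G,\rho)$ is stationary and $\E\log|B^G_\rho(r)|\le O(\log r)$, then almost surely every harmonic function of sublinear growth on $G$ is constant.
\end{theorem}

Results on faster growth have required more structure. Finite dimensionality is proved in \cite{BDCKY15} under anchored volume doubling and Poincar\'e inequalities, and that paper raises the question of whether stationarity and polynomial growth suffice. For ergodic coefficients on $\R^d$ or $\Z^d$, the strictly subquadratic harmonic functions are classified under ellipticity or moment conditions \cite{GNO14,BFO16,Ngu19}. Eberhard and Manners remark that their strategy for Lipschitz functions appears to be applicable to stationary random graphs, but they do not pursue this.

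Define the growth exponents of a graph and of a function on it by
\[
\gr(G)=\liminf_{r\to\infty}\frac{\log|B^G_\rho(r)|}{\log r}\,,\qquad
\ord(h)=\limsup_{r\to\infty}\frac{\log\bigl(1+\max_{B^G_\rho(r)}|h|\bigr)}{\log r}\,.
\]
Neither depends on $\rho$, and $\gr(G)\ge1$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(G,\rho)$ be any stationary random graph. Almost surely on the event $\{\gr(G)<\infty\}$, both of the following hold.
\begin{enumerate}
\item Every harmonic function of sublinear growth is constant.
\item For every $m\ge1$ and all harmonic functions $h_1,\dots,h_m$ that are linearly independent modulo constants,
\begin{equation}\label{eq:main}
\sum_{i=1}^m\bigl(2-\ord(h_i)\bigr)\le\gr(G)\,.
\end{equation}
\end{enumerate}
\end{theorem}

By Fatou's lemma, the hypothesis of Theorem~\ref{thm:GLP} implies $\E[\gr(G)]<\infty$. So part (1) contains that theorem, and it needs polynomial growth only along a random sequence of radii. Part (2) gives
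\[
\dim\{h\text{ harmonic}:\ord(h)\le\alpha\}\le1+\frac{\gr(G)}{2-\alpha}\qquad\text{for all }\alpha<2\,.
\]
At $\alpha=1$, this extends the bound of \cite{EM26} for simple random walk to all stationary random graphs.

Theorem~\ref{thm:main} says that the exponents of non-constant harmonic functions are at least $1$ and obey \eqref{eq:main}. Every extremal case occurs.

\begin{theorem}\label{thm:sharp}
Suppose $\alpha_1,\alpha_2,\ldots\in[1,2]$ and $s=\sum_i(2-\alpha_i)\in[1,\infty)$. There is a stationary random graph with degrees at most $5$ such that, almost surely,
\[
\sup_x|B^G_x(r)|\le r^{s+o(1)},\qquad \gr(G)=s\,,
\]
and $G$ carries harmonic functions $h_1,h_2,\dots$, linearly independent modulo constants, with $\ord(h_i)=\alpha_i$ for every $i$. The $o(1)$ term is deterministic.
\end{theorem}

Taking $\alpha_i=2-2^{-i}$ gives a graph of almost linear growth on which the harmonic functions with $h(x)=o(d_G(\rho,x)^2)$ form an infinite-dimensional space. Thus the question of \cite{BDCKY15}, for functions of growth $O(r^\alpha)$, has a positive answer exactly when $\alpha<2$.

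\paragraph{Random walk and the rate of escape.}
On a graph of polynomial growth, the Varopoulos--Carne bound \cite{Car85,Var85} gives $\E_\rho[d_G(\rho,X_n)^2]\le O(n\log n)$, and the logarithm is needed in general \cite{BP89}. The main step in \cite{GLP17} removes it at infinitely many times for stationary random graphs, using metric embeddings and mass transport. We show that stationarity is unnecessary, and that most times are good.

\begin{theorem}\label{thm:diffusive}
For every rooted graph $(G,\rho)$ and every $N\ge1$,
\begin{equation}\label{eq:diffusive}
\sum_{n=1}^N\frac{\E_\rho[d_G(\rho,X_n)^2]}{n^2}\le2\log\mu_G(B^G_\rho(N))+3\,.
\end{equation}
Moreover, if $\mu_G(B^G_\rho(r))\le r^{s+o(1)}$, then the left side is at most $(s+o(1))\log N$.
\end{theorem}

The last bound is an equality on $\Z$. It implies that the times with $\E_\rho[d_G(\rho,X_n)^2]>Cn$ have upper logarithmic density at most $s/C$. Under the hypothesis of Theorem~\ref{thm:GLP}, the right side of \eqref{eq:diffusive} has expectation $O(\log N)$. Hence even the annealed mean square displacement is $O(n)$ on a deterministic set of times of positive lower logarithmic density.

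Kesten \cite{Kes86} showed that the walk on a stationary random subgraph of $\Z^d$ is at most diffusive in the Euclidean metric. Ganguly, Lee, and Peres asked whether it is at most diffusive at all times in the intrinsic metric. For $d\le2$ this follows from the Markov type of planar graphs \cite{DLP13}; see \cite[\S2.2]{GL20}. In all other dimensions it fails as badly as the Varopoulos--Carne bound allows.

\begin{theorem}\label{thm:Z3}
There are a constant $c>0$, deterministic times $t_k\to\infty$, and a stationary random subgraph $(G,\rho)$ of $\Z^3$, contained in a translate of $\Z^2\times\{0,1\}$, such that almost surely
\[
\E_\rho\bigl[d_G(\rho,X_{t_k})^2\bigr]\ge c\,t_k\log t_k\qquad\text{for all sufficiently large }k\,.
\]
\end{theorem}

The examples of \cite{GLP17} are abstract graphs, and they reach $t\log t/f(t)$ for any prescribed $f\to\infty$.

\subsection{Reducing to deterministic statements}

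We use stationarity through one consequence of the ergodic theorem. Call a set $A$ of vertices of a rooted graph \emph{frequent} if
\[
\liminf_{T\to\infty}\frac1T\sum_{j=0}^{T-1}\Pr_\rho(X_{Kj}\in A)>0\qquad\text{for every }K\ge1\,.
\]

\begin{lemma}\label{lem:frequent}
Let $(G,\rho)$ be stationary, let $\cA$ be a Borel set of rooted graphs, and put $A=\{x:(G,x)\in\cA\}$. Almost surely, if $\rho\in A$ then $A$ is frequent.
\end{lemma}

\begin{proof}
The sequence $\1_{\cA}(G,X_{Kj})$ is stationary. By Birkhoff's theorem, its averages converge almost surely to the conditional probability $W$ of $\{\rho\in A\}$ given the invariant $\sigma$-field. Moreover $\Pr(\rho\in A,\,W=0)=\E[W\1_{\{W=0\}}]=0$. Now condition on $(G,\rho)$ and use bounded convergence.
\end{proof}

\begin{definition}
Let $\alpha\in[0,\infty)^m$, $K\ge1$, and $\eta>0$. A vertex $x$ is \emph{$(\alpha,K,\eta)$-nondegenerate} if there are harmonic functions $h_1,\dots,h_m$ and vertices $x_0,\dots,x_m$ such that $|h_k(y)|\le(1+d_G(x,y))^{\alpha_k}$ for all $k$ and $y$, and
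\[
\min_i p_K(x,x_i)\ge\eta\,,\qquad\Bigl|\det\bigl[h_k(x_i)-h_k(x_0)\bigr]_{i,k=1}^m\Bigr|\ge\eta\,.
\]
\end{definition}

\begin{theorem}\label{thm:det-dim}
If the $(\alpha,K,\eta)$-nondegenerate vertices of a rooted graph $(G,\rho)$ form a frequent set, then $\sum_{k=1}^m(2-\alpha_k)\le\gr(G)$.
\end{theorem}

For $k\ge1$, let $C_k(G,x)\in[0,\infty]$ be the infimum of those $C$ for which some harmonic function $h$ satisfies
\[
\E_x|h(X_1)-h(x)|=1\qquad\text{and}\qquad|h(y)|\le C+d_G(x,y)/k\quad\text{for all }y\,.
\]

\begin{theorem}\label{thm:det-sub}
Let $(G,\rho)$ be a rooted graph and let $c_1,c_2,\ldots<\infty$. If $\{x:C_k(G,x)<c_k\text{ for all }k\}$ is frequent, then $\gr(G)=\infty$.
\end{theorem}

These two theorems are proved in Sections~\ref{sec:dim} and~\ref{sec:diff}. Let us deduce the main result from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Along a locally convergent sequence of rooted graphs, pointwise bounded harmonic functions have a harmonic subsequential limit. Therefore the conditions ``$C_k(G,\rho)\le c$'' and ``$\rho$ is $(\alpha,K,\eta)$-nondegenerate'' define closed sets of rooted graphs.

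(1) Let $\cB$ be the set of rooted graphs with $\gr(G)<\infty$ and $C_k(G,\rho)<\infty$ for all $k$. If $\Pr(\cB)>0$, choose $c_k$ with $\Pr(\cB\cap\{C_k\ge c_k\})\le3^{-k}\Pr(\cB)$. Then with positive probability, $\gr(G)<\infty$ and $C_k(G,\rho)<c_k$ for all $k$. This contradicts Lemma~\ref{lem:frequent} and Theorem~\ref{thm:det-sub}, so $\Pr(\cB)=0$.

The walk reaches each vertex with positive probability. By stationarity, it follows that almost surely $(G,x)\notin\cB$ for every $x$. On the other hand, if a sublinear harmonic function varies along an edge at $x$, then a multiple of it shows that $C_k(G,x)<\infty$ for all $k$.

(2) By Lemma~\ref{lem:frequent} and Theorem~\ref{thm:det-dim}, the following holds almost surely for all $m,K$ and all rational $\alpha,\eta$: if $\rho$ is $(\alpha,K,\eta)$-nondegenerate, then $\sum_k(2-\alpha_k)\le\gr(G)$.

Let $h=(h_1,\dots,h_m)$ be as in the statement; we may assume that all orders are finite. Choose rational $\alpha_k>\ord(h_k)$ and rescale so that $|h_k(y)|\le(1+d_G(\rho,y))^{\alpha_k}$. By independence, $h(B^G_\rho(K))$ affinely spans $\R^m$ for some $K\ge1$. If $d_G(\rho,y)=j\le K$, then $h(y)=\sum_zp_{K-j}(y,z)h(z)$ is an average over vertices $z$ with $p_K(\rho,z)>0$. So the support of $p_K(\rho,\cdot)$ contains $x_0,\dots,x_m$ with affinely independent images, and $\rho$ is $(\alpha,K,\eta)$-nondegenerate for small $\eta$. Let $\alpha_k\downarrow\ord(h_k)$.
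\end{proof}

\subsection{Dimension via martingales}

The arguments of \cite{CM97,Kle10} rest on a Poincar\'e inequality, which we do not have. We use a packing principle instead. Suppose that a martingale in $\R^m$ takes $N$ values and stays of unit size for $T$ steps. Then the possible outcomes of a typical step span a simplex of volume $O(N/T^m)$. This is an estimate of Aleksandrov--Krylov type; see \cite[Ch.~2]{Kry80}, and \cite{Law82} for walks on $\Z^d$. The case $m=1$ is close to the weight lemma of \cite{BRRY14}.

In a ball of radius $r$ we can take $T\approx r^2$ and $N\approx r^s$. Harmonic functions of orders $\alpha_k$, scaled to unit size, give simplices of volume $r^{-\sum\alpha_k}$. This suggests \eqref{eq:main}. The difficulty is that the functions witnessing nondegeneracy depend on the vertex, while the packing principle concerns one martingale. We resolve this by solving the Dirichlet problem with independent Cauchy boundary values, which detect $\ell_1$ norms as in Indyk's stable projections \cite{Ind06}. One random solution then serves a constant fraction of the nondegenerate vertices, at the cost of a logarithm.

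\section{Martingales, projections, and exit times}\label{sec:dim}

\subsection{Control of determinants}

\begin{lemma}\label{lem:abp}
Let $Q$ be a Markov kernel on a finite set $U$, let $\rho\in U$, and put $q_j=Q^j(\rho,\cdot)$. Suppose $f:U\to\R^m$ satisfies $Qf=f$. Let $A\subseteq U$ and $\eta,D>0$, and suppose that for each $x\in A$ there are $x_0,\dots,x_m$ with
\[
\min_iQ(x,x_i)\ge\eta\,,\qquad\bigl|\det\bigl(f(x_1)-f(x_0),\dots,f(x_m)-f(x_0)\bigr)\bigr|\ge D\,.
\]
Then for every $T\ge1$,
\[
D^{1/m}\sum_{j=0}^{T-1}\sum_{x\in A}q_j(x)^{1+1/m}\le\frac{4m}{\eta}\sum_{x\in U}q_T(x)\|f(x)\|_1\,.
\]
\end{lemma}

\begin{proof}
Let $Z$ be uniform in $[-\frac12,\frac12]^m$. We construct $Y_0=\rho,Y_1,\dots,Y_T$ so that $Y_j$ has law $q_j$, while $f(Y_j)$ drifts in the direction of $Z$.

Suppose that $Y_j$ has been constructed, and consider $x$ with $q_j(x)>0$. If $x\notin A$, then on $\{Y_j=x\}$ we sample $Y_{j+1}$ from $Q(x,\cdot)$, independently of $Z$.

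If $x\in A$, let $\nu$ be the law of $Z$ given $Y_j=x$. It has density at most $1/q_j(x)$. Put $u_i=f(x_i)-f(x_0)$, let $c_i$ be a median of $\langle z,u_i\rangle$ under $\nu$, and let $b=\frac14(Dq_j(x))^{1/m}$. The parallelepiped
\[
\{z:|\langle z,u_i\rangle-c_i|\le b\text{ for }i=1,\dots,m\}
\]
has volume at most $(2b)^m/D=2^{-m}q_j(x)$, and hence $\nu$-measure at most $\frac12$. So for some $i$ we have $\int|\langle z,u_i\rangle-c_i|\,d\nu\ge b/(2m)$. For this $i$, let $\sigma(z)$ be the sign of $\langle z,u_i\rangle-c_i$. Since $\nu$ has a density,
\[
\int\sigma\,d\nu=0\,,\qquad\int\sigma(z)\langle z,u_i\rangle\,d\nu\ge\frac b{2m}\,.
\]
On $\{Y_j=x\}$, sample $Y_{j+1}$ from the probability vector $Q(x,\cdot)+\eta\,\sigma(Z)(\delta_{x_i}-\delta_{x_0})$.

Since $\int\sigma\,d\nu=0$, the law of $Y_{j+1}$ is $q_{j+1}$. Since $Qf=f$, the mean of $f(Y_{j+1})-f(Y_j)$ given $Z$ and $Y_j=x$ is $\eta\,\sigma(Z)u_i$ for $x\in A$, and zero otherwise. Therefore
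\[
\E\langle Z,f(Y_{j+1})-f(Y_j)\rangle\ge\frac{\eta D^{1/m}}{8m}\sum_{x\in A}q_j(x)^{1+1/m}\,.
\]
Sum over $j$, and use $\E\langle Z,f(Y_0)\rangle=0$ and $\langle Z,f(Y_T)\rangle\le\frac12\|f(Y_T)\|_1$.
\end{proof}

\subsection{Cauchy projections}

\begin{lemma}\label{lem:cauchy}
Let $\Sigma$ be a finite set and $\Phi$ an $m$-linear form on $\R^\Sigma$. Suppose that all entries of $\xi_1,\dots,\xi_m\in\R^\Sigma$ are independent standard Cauchy variables. Then with probability at least $2^{-m}$,
\[
|\Phi(\xi_1,\dots,\xi_m)|\ge\max\bigl\{|\Phi(g_1,\dots,g_m)|:\|g_1\|_\infty,\dots,\|g_m\|_\infty\le1\bigr\}\,.
\]
\end{lemma}

\begin{proof}
Let $D_k$ be the maximum of $|\Phi(\xi_1,\dots,\xi_k,g_{k+1},\dots,g_m)|$ over $\|g_i\|_\infty\le1$. Condition on $\xi_1,\dots,\xi_k$ and fix maximizers. The functional $g\mapsto\Phi(\xi_1,\dots,\xi_k,g,g_{k+2},\dots,g_m)$ has coefficient vector of $\ell_1$ norm $D_k$. Its value at $\xi_{k+1}$ is thus distributed as $D_k$ times a standard Cauchy variable. So $D_{k+1}\ge D_k$ with conditional probability at least $\frac12$, and $\Pr(D_m\ge D_0)\ge2^{-m}$.
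\end{proof}

\subsection{The dimension bound}

The Varopoulos--Carne bound \cite[Thm.~13.4]{LP16} states that
\[
p_n(x,y)\le2\sqrt{\deg_G(y)/\deg_G(x)}\;e^{-d_G(x,y)^2/2n}\,.
\]
Let $\tau_r$ be the first time at which the walk is at distance $r$ from $\rho$, and put $T(r)=\lfloor r^2/\log^2r\rfloor$. A union bound gives $\Pr_\rho(\tau_r\le T(r))\le2T(r)\,\mu_G(B^G_\rho(r))\,e^{-(\log^2r)/2}$. Hence
\begin{equation}\label{eq:exit}
T(r)\,\Pr_\rho(\tau_r\le T(r))\to0\quad\text{along any sequence $r\to\infty$ with }\mu_G(B^G_\rho(r))\le r^{O(1)}.
\end{equation}
Note also that $\mu_G(B^G_\rho(r))\le|B^G_\rho(r+1)|^2$.

\begin{proof}[Proof of Theorem~\ref{thm:det-dim}]
We may assume $\gr(G)<\infty$. Let $r\to\infty$ along a sequence on which $N=|B^G_\rho(2r)|=r^{\gr(G)+o(1)}$. Put $U=B^G_\rho(2r)$ and let $\Sigma$ be the sphere of radius $2r$ about $\rho$. Let $Q$ be the $K$-step kernel of the walk stopped on $\Sigma$, let $q_j=Q^j(\rho,\cdot)$, and put $T=\lfloor T(r)/K\rfloor$.

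Let $A$ be the set of nondegenerate vertices in $B^G_\rho(r)$. For $r\ge K$ and $x\in A$ we have $Q(x,\cdot)=p_K(x,\cdot)$. By the hypothesis and \eqref{eq:exit}, there is $\delta>0$ such that $\sum_{j<T}q_j(A)\ge\delta T$ for all large $r$. For $A'\subseteq A$, write
\[
W(A')=\sum_{j<T}\sum_{x\in A'}q_j(x)^{1+1/m}\,.
\]
This sum has at most $TN$ terms, so H\"older's inequality gives
\begin{equation}\label{eq:W}
W(A)\ge\delta^{1+1/m}\,TN^{-1/m}\,.
\end{equation}

Let $\omega_x$ be the hitting distribution of $\Sigma$ from $x\in U$. With $\xi_1,\dots,\xi_m$ as in Lemma~\ref{lem:cauchy}, define
\[
f(x)=\bigl(\langle\omega_x,\xi_1\rangle,\dots,\langle\omega_x,\xi_m\rangle\bigr)\,,
\]
so that $Qf=f$. Fix $x\in A$, with its functions $h_k$ and vertices $x_i$, and consider the form
\[
\Phi(g_1,\dots,g_m)=\det\bigl[\langle\omega_{x_i}-\omega_{x_0},g_k\rangle\bigr]_{i,k=1}^m\,.
\]
We have $|h_k|\le(4r)^{\alpha_k}$ on $\Sigma$, and $\langle\omega_y,h_k|_\Sigma\rangle=h_k(y)$ for $y\in U$. By Lemma~\ref{lem:cauchy}, with probability at least $2^{-m}$,
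\begin{equation}\label{eq:D}
\bigl|\det\bigl(f(x_i)-f(x_0)\bigr)_{i=1}^m\bigr|\ge D:=\eta\,(4r)^{-\sum_k\alpha_k}\,.
\end{equation}
Let $A'$ be the random set of $x\in A$ that satisfy \eqref{eq:D}. Then $\E\,W(A')\ge2^{-m}W(A)$ and $W(A')\le W(A)$. So with probability at least $2^{-m-1}$,
\begin{equation}\label{eq:Wprime}
W(A')\ge2^{-m-1}W(A)\,.
\end{equation}

Next, since $\sum_xq_T(x)\omega_x=\omega_\rho$,
\[
\sum_xq_T(x)\|f(x)\|_1\le\sum_{k=1}^m\sum_{y\in\Sigma}\omega_\rho(y)|\xi_k(y)|\,.
\]
With probability $1-O(m/N)$, every $|\xi_k(y)|$ is at most $N^2$, and $\E[|\xi_k(y)|\1_{\{|\xi_k(y)|\le N^2\}}]=O(\log N)$. By Markov's inequality, there is a constant $C_m$ such that for large $r$ the right side is at most $C_m\log N$ with probability greater than $1-2^{-m-1}$.

Fix an outcome in which this bound and \eqref{eq:Wprime} both hold. Lemma~\ref{lem:abp}, applied to $A'$ and combined with \eqref{eq:W}, yields $D\,T^m\le O(N\log^mN)$ with a constant independent of $r$. Comparing exponents of $r$ gives $2m-\sum_k\alpha_k\le\gr(G)$.
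\end{proof}

\section{Diffusive estimates}\label{sec:diff}

We write $\KL(\nu\,\|\,\nu')$ for relative entropy, and use the standard inequalities
\begin{equation}\label{eq:KL}
2\|\nu-\nu'\|_{TV}^2\le\KL(\nu\,\|\,\nu')\,,\qquad\sum\bigl(\sqrt\nu-\sqrt{\nu'}\bigr)^2\le\KL(\nu\,\|\,\nu')\,.
\end{equation}

\subsection{Entropy and time reversal}

The idea of bounding displacement by entropy production goes back to Nash \cite{Nash58}; see \cite{Bar04} for its use on graphs. We apply it to the second moment and sum over scales, so that no heat kernel estimate is needed.

\begin{proof}[Proof of Theorem~\ref{thm:diffusive}]
In proving \eqref{eq:diffusive} we allow $G$ to be finite, with at least one edge. Put
\[
q_n=p_n(\rho,\cdot)\,,\qquad M_n=\E_\rho[d_G(\rho,X_n)^2]\,,\qquad\mathsf S_n=\sum_xq_n(x)\log\frac{\deg_G(x)}{q_n(x)}\,.
\]
Then $\mathsf S_0\ge0$, and $\mathsf S_N\le\log\mu_G(B^G_\rho(N))$ by Jensen's inequality. Let $\hat p_n(x,\cdot)$ be the law of $X_{n-1}$ given $X_n=x$. For a neighbor $y$ of $x$,
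\[
\frac{\hat p_n(x,y)}{p_1(x,y)}=\frac{q_{n-1}(y)/\deg_G(y)}{q_n(x)/\deg_G(x)}\,.
\]
Writing $\kappa_n(x)=\KL(\hat p_n(x,\cdot)\,\|\,p_1(x,\cdot))$, we get $\E_\rho[\kappa_n(X_n)]=\mathsf S_n-\mathsf S_{n-1}$.

On the neighbors of $x$, the function $\varphi=d_G(\rho,\cdot)^2/2n$ takes values in an interval of length $w=2d_G(\rho,x)/n$. By \eqref{eq:KL},
\[
\sum_y\bigl(p_1(x,y)-\hat p_n(x,y)\bigr)\varphi(y)\le w\sqrt{\kappa_n(x)/2}\le\kappa_n(x)+\frac{w^2}8\,.
\]
Averaging over $x$ with law $q_n$ gives
\[
\frac{M_{n+1}-M_{n-1}}n-\frac{M_n}{n^2}\le2(\mathsf S_n-\mathsf S_{n-1})\,.
\]
Sum over $n=1,\dots,N$. For $2\le n\le N$, the coefficient of $M_n$ on the left is at least $\frac1{n-1}-\frac1{n+1}-\frac1{n^2}\ge\frac1{n^2}$. The coefficient of $M_{N+1}$ is positive, that of $M_1=1$ is at least $-\frac32$, and $M_0=0$. This proves \eqref{eq:diffusive}.

Now apply \eqref{eq:diffusive} to the graph induced on $B^G_\rho(r)$. Distances from $\rho$ are unchanged, and the two walks agree up to time $\tau_r$. Thus
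\[
\sum_{n=1}^{T(r)}\frac{M_n}{n^2}\le2\log\mu_G(B^G_\rho(r))+3+T(r)\,\Pr_\rho(\tau_r\le T(r))\,.
\]
Given $N$, take the least $r$ with $T(r)\ge N$, so that $2\log r\sim\log N$. The second assertion follows from \eqref{eq:exit}.
\end{proof}

\subsection{Harmonic functions of sublinear growth}

Let $\mathsf H_n(x)$ be the Shannon entropy of $p_n(x,\cdot)$. For $n\ge1$, let
\[
I_n(x)=\mathsf H_n(x)-\E_x[\mathsf H_{n-1}(X_1)]\ge0
\]
be the mutual information of $X_1$ and $X_n$ under $\Pr_x$. We include a proof of the following inequality from \cite{BDCKY15}.

\begin{lemma}\label{lem:gradient}
If $h$ is harmonic, then $\bigl(\E_x|h(X_1)-h(x)|\bigr)^2\le4I_n(x)\,\E_x[h(X_n)^2]$.
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $(X_1,X_n)$ and $\nu'$ the product of its marginals, so that $\KL(\nu\,\|\,\nu')=I_n(x)$. By harmonicity,
\[
\E_x|h(X_1)-h(x)|=\sum_z\Bigl|\sum_y(\nu-\nu')(z,y)\,h(y)\Bigr|\,.
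\]
Write $\nu-\nu'=(\sqrt\nu-\sqrt{\nu'})(\sqrt\nu+\sqrt{\nu'})$, and apply Cauchy--Schwarz, \eqref{eq:KL}, and $(\sqrt\nu+\sqrt{\nu'})^2\le2(\nu+\nu')$.
\end{proof}

The proofs in \cite{BDCKY15,GLP17} use the annealed entropy, which may be infinite in our setting. We average along the walk in a fixed graph instead. For each $t\ge1$, the sum $\sum_{j<t}\E_\rho[I_{t-j}(X_j)]$ telescopes to $\mathsf H_t(\rho)\le\log|B^G_\rho(t)|$. Summing over $t\le2T$ and discarding non-negative terms gives
\begin{equation}\label{eq:telescope}
\frac1T\sum_{j=0}^{T-1}\E_\rho\Bigl[\sum_{n=1}^TI_n(X_j)\Bigr]\le2\log|B^G_\rho(2T)|\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:det-sub}]
Let $A$ be the set in the statement, and suppose that $\gr(G)<\infty$. Then there are $s,\delta>0$ and arbitrarily large $T$ such that $|B^G_\rho(3T)|\le T^s$ and $\sum_{j<T}\Pr_\rho(X_j\in A)\ge\delta T$.

Fix $k$, and let $x\in A\cap B^G_\rho(T)$. Lemma~\ref{lem:gradient} gives
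\[
1\le8I_n(x)\bigl(c_k^2+k^{-2}\,\E_x[d_G(x,X_n)^2]\bigr)\,.
\]
Since $\mu_G(B^G_x(T))\le T^{2s}$, inequality \eqref{eq:diffusive} shows that for $T$ large in terms of $k$,
\[
\sum_{n=1}^T\frac1{n^2I_n(x)}\le16c_k^2+\frac{8(4s\log T+3)}{k^2}\le\frac{33s\log T}{k^2}\,.
\]
By Cauchy--Schwarz and $\sum_{n\le T}1/n\ge\log T$, we obtain $\sum_{n\le T}I_n(x)\ge k^2\log T/(33s)$. Inserting this into \eqref{eq:telescope} yields $\delta k^2\le66s^2$. As $k$ was arbitrary, this is a contradiction.
\end{proof}

\section{Existence of extremal graphs}

We now prove Theorem~\ref{thm:sharp}. The graph is built one scale at a time, together with its harmonic functions. At a given scale, each coordinate $h_i$ is treated in one of two ways. Either copies of the previous graph are placed in series in direction $i$, which costs volume and keeps the slope of $h_i$. Or the currents in direction $i$ are merged, which costs no volume and raises the slope. The first option is used at a proportion $2-\alpha_i$ of the scales.

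\subsection{Blocks}

\begin{definition}
A \emph{block} with $n$ directions consists of a finite connected graph $H$, a \emph{length} $\ell\ge4$ that is a power of two, \emph{slopes} $F_1,\dots,F_n>0$, a map $h:V(H)\to\R^n$, and disjoint pairs $(t^-,t^+)$ of leaves, called \emph{terminals}. Each pair has a direction in $\{1,\dots,n\}$, and every direction occurs. We require the following.
\begin{enumerate}
\item The map $h$ is harmonic off the terminals, and $h_i$ is $F_i$-Lipschitz.
\item For a pair of direction $i$, we have $h(t^+)-h(t^-)=\ell F_ie_i$. The increment of $h$ from the neighbor of $t^\pm$ to $t^\pm$ is $\pm F_ie_i$.
\item Each terminal is at distance at least $\ell/4$ from all other terminals and from all vertices of degree at least $3$.
\end{enumerate}
\end{definition}

We describe three operations on blocks. To \emph{extend} $(v^-,v^+)$ by $p$ in direction $i$ means to attach to each $v^\pm$ a new path of length $p$, along which $h$ changes by $\pm F_ie_i$ per step. Here $F_i$ is the slope in the new block. The two free ends form a terminal pair of direction $i$.

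\paragraph{Doubling.}
As in Laakso's construction \cite{Laa00}, take two copies of the block, with the same $h$, and identify corresponding terminals. Keep $\ell$, double every slope, and extend every pair by $\ell/4$. Then $h$ is harmonic at the identified vertices. The difference across a new pair is $(\ell F_i+\frac\ell2\cdot2F_i)e_i=\ell\cdot2F_ie_i$ in terms of the old slope, so the result is a block.

\paragraph{Adding a direction.}
This is done only immediately after a doubling. Set $h_{n+1}=0$ and $F_{n+1}=1$. Choose one of the identified vertices $v$, and extend $(v,v)$ by $\ell/2$ in direction $n+1$.

\paragraph{Concatenation.}
The parameters are a non-empty set $S\subseteq\{1,\dots,n\}$ and a divisor $a=2^k\ge2$ of $\ell$. The new length is $2a\ell$. The new slopes are $F_i$ for $i\in S$, and $aF_i$ for $i\notin S$.

For $z\in\{0,\dots,a-1\}^S$, take a copy $H_z$ of $H$ carrying the map $h+\sum_{i\in S}z_i\ell F_ie_i$. A \emph{row in direction $i$} is a set of $a$ copies whose indices differ only in $z_i$. For each pair of direction $i\in S$, identify $t^+$ in $H_z$ with $t^-$ in $H_{z+e_i}$ whenever both copies exist. By property (2), $h$ is well defined and harmonic there. The two ends of each row differ by $a\ell F_ie_i$, and we extend them by $a\ell/2$.

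It remains to merge the terminals of the other directions. Fix $j\in S$. Consider a terminal $t^\pm$ of direction $i\notin S$ and its copies $t_0,\dots,t_{a-1}$ along a row in direction $j$. Thus $h(t_u)=h(t_0)+u\ell F_je_j$. Take $k$ new paths $\gamma_0,\dots,\gamma_{k-1}$, with vertices $\gamma_q(y)$ for $y=0,\dots,a\ell$, and put
\[
\Lambda_q=\bigl\{2^q\ell(u+\tfrac12):0\le u<2^{k-q}\bigr\}\qquad(0\le q\le k)\,.
\]
Identify $\gamma_0(\ell(u+\frac12))$ with $t_u$. For $1\le q<k$ and $y\in\Lambda_q$, identify $\gamma_q(y)$ with $\gamma_{q-1}(y)$. Define
\begin{align*}
\psi_q(y)&=2^q\max\bigl\{0,\;2^{q-1}\ell-\dist(y,\Lambda_{q+1})\bigr\}\,,\\
h(\gamma_q(y))&=h(t_0)+\Bigl(y-\frac\ell2\Bigr)F_je_j\pm\Bigl(\frac{(4^q-1)\ell}6+\psi_q(y)\Bigr)F_ie_i\,.
\end{align*}
The function $\psi_q$ vanishes on $\Lambda_q$ and near both ends, and it equals $4^q\ell/2$ on $\Lambda_{q+1}$. So the definition respects the identifications. The second difference of $\psi_q$ is $2^q$ on $\Lambda_q$, is $-2^{q+1}$ on $\Lambda_{q+1}$, and is zero elsewhere. Hence $h$ is harmonic at each $t_u$, and at all other interior vertices of these paths except the \emph{outlet} $\gamma_{k-1}(a\ell/2)$. There the increments to the neighbors sum to $\mp aF_ie_i$.

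Do this for every such terminal and row. The outlets arising from $t^-$ and $t^+$ in the same row differ by $\frac13(a^2+2)\ell F_ie_i$. Extend them in direction $i$ by
\[
p=a\ell-\frac{(a^2+2)\ell}{6a}\,,
\]
which is an integer in $[a\ell/2,a\ell]$ because $6$ divides $a^2+2$. This makes $h$ harmonic at the outlets and gives a difference of $2a\ell\cdot aF_ie_i$. Finally, the two ends of each $\gamma_q$ differ by $a\ell F_je_j$; extend them by $a\ell/2$ in direction $j$. The result is a block.

\subsection{The recursive construction}

We first choose non-empty sets $S_k\subseteq\{1,\dots,k\}$ such that, for every $i$,
\begin{equation}\label{eq:Sk}
\frac2{K^2}\sum_{k<K}k\,\1_{\{i\in S_k\}}\to2-\alpha_i\,,\qquad\frac2{K^2}\sum_{k<K}k\,|S_k|\to s\,.
\end{equation}
Partition $[0,s)$ into consecutive half-open intervals $J_i$ of lengths $2-\alpha_i\le1$. For $u$ uniform in $[0,1)$, the set $\{i:J_i\cap(u+\Z)\ne\emptyset\}$ is non-empty, has at most $\lceil s\rceil$ elements, and contains $i$ with probability $2-\alpha_i$. Take independent samples, and replace the $k$th by $\{1\}$ if it is not contained in $\{1,\dots,k\}$. By the strong law of large numbers, almost surely the replaced indices have density zero and \eqref{eq:Sk} holds. Fix such an outcome.

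Let $H_1$ be a path of length $\ell_1=4$, with one direction and slope $1$. In \emph{stage $k$} we obtain $H_{k+1}$ from $H_k$ as follows: concatenate with $S=S_k$ and $a=2^k$, double $g_k=\lceil\log_2(8(1+2k))\rceil$ times, and add a direction. Thus $H_k$ has $k$ directions and length $\ell_k=2^{1+k(k+1)/2}$, and all degrees are at most $5$. The graph $H_{k+1}$ contains $2^{k|S_k|+g_k}$ edge-disjoint copies of $H_k$. Let $\eta_k<1$ be the proportion of its edges that lie in none of them.

\begin{lemma}\label{lem:sizes}
We have $\sum_k\eta_k<\infty$ and $|E(H_k)|=\ell_k^{s+o(1)}$. For each fixed $i$, the $i$th slope of $H_k$ is $\ell_k^{\alpha_i-1+o(1)}$.
\end{lemma}

\begin{proof}
For a block with $N$ terminal pairs, put $\theta=N\ell/|E(H)|$. Concatenation multiplies $N$ by at most $(1+2k)a^{|S|-1}$, the length by $2a$, and the number of edges by at least $a^{|S|}$. So it multiplies $\theta$ by at most $2(1+2k)$. Doubling multiplies $\theta$ by at most $\frac12$, and adding a direction by at most $2$. Each stage therefore multiplies $\theta$ by at most $\frac12$.

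In each operation, every resulting pair accounts for at most $\ell'$ new edges, where $\ell'$ is the new length. The proportion of new edges is thus at most the new value of $\theta$. Hence $\eta_k=O(k2^{-k})$.

It follows that $\log_2|E(H_K)|=\sum_{k<K}k|S_k|+O(K\log K)$. The binary logarithm of the $i$th slope of $H_K$ is $\sum_{i\le k<K}k\1_{\{i\notin S_k\}}+O(K\log K)$. Now use \eqref{eq:Sk} and $\log_2\ell_K\sim K^2/2$.
\end{proof}

\subsection{Passing to a stationary random graph}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
We couple uniformly random directed edges $\vec e_k$ of $H_k$. With probability $1-\eta_k$, let $\vec e_{k+1}$ be the image of $\vec e_k$ in a uniformly chosen copy of $H_k$. Otherwise choose it uniformly among the directed edges outside these copies. The tail $\rho_k$ of $\vec e_k$ has the stationary distribution of $H_k$.

By Borel--Cantelli, the first alternative occurs for all large $k$. This gives an increasing sequence $H_k\subseteq H_{k+1}\subseteq\cdots$ with a common root $\rho$. Let $G$ be its union. Only the terminals of $H_k$ acquire further edges, and they are at distance at least $\ell_k/4$ from the copies of $H_{k-1}$. So for large $k$, the ball $B^G_\rho(\ell_k/4-1)$ lies in $H_k$ and avoids its terminals. Thus $(H_k,\rho_k)\to(G,\rho)$ locally, and $(G,\rho)$ is stationary.

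On each copy of $H_k$, the first $k$ coordinates of the map of $H_{k+1}$ agree with the map of $H_k$ up to additive constants. Normalizing by $h_i(\rho)=0$, we obtain harmonic functions $h_1,h_2,\dots$ on $G$. They are independent modulo constants, because only $h_i$ varies along a terminal edge of direction $i$. The Lipschitz property, Lemma~\ref{lem:sizes}, and $\log\ell_{k+1}\sim\log\ell_k$ give $\ord(h_i)\le\alpha_i$.

To bound the volume, call a vertex of degree at least $3$ a \emph{junction}, and fix $k$. If a junction of $G$ is already a junction in a copy of $H_k$, then its $\ell_k/4$-neighborhood lies in that copy, by property (3). Any other junction was created in stage $k$ or later. No further junction lies at distance less than $\ell_k/4$ from it, by property (3), the spacing of the sets $\Lambda_q$, and the lengths of the extensions.

A ball of radius $r<\ell_k/8$ therefore either lies in a copy of $H_k$, or contains at most one junction and has $O(r)$ vertices. Since $s\ge1$, Lemma~\ref{lem:sizes} gives $\sup_x|B^G_x(r)|\le r^{s+o(1)}$. Finally, Theorem~\ref{thm:main} yields
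\[
s=\sum_i(2-\alpha_i)\le\sum_i\bigl(2-\ord(h_i)\bigr)\le\gr(G)\le s\,,
\]
so $\gr(G)=s$ and $\ord(h_i)=\alpha_i$ for all $i$.
\end{proof}

\section{Exceptional times in three dimensions}

We turn to Theorem~\ref{thm:Z3}. As in \cite{GLP17}, the source of superdiffusivity is a stretched expander. There, the smaller scales hang from the expander and delay the walk by an unbounded factor. Here all scales share one family of parallel lines, so the delay stays bounded. In this section, $O(\cdot)$ hides only absolute constants.

\subsection{Wires and bridges}

We use a family of $3$-regular expanders. Thus there are arbitrarily large $3$-regular graphs $\Gamma$ such that every $a:V(\Gamma)\to\R$ with mean $\bar a$ satisfies
\begin{equation}\label{eq:expander}
\sum_u(a_u-\bar a)^2\le O(1)\sum_{uu'\in E(\Gamma)}(a_u-a_{u'})^2\,.
\end{equation}
Let $\Gamma_k$ be such a graph on $\{0,\dots,n_k-1\}$. By Vizing's theorem, we may properly color its edges with $0,1,2,3$. Put $N_0=1$ and $N_k=n_kN_{k-1}$, and let $L_k$ be the power of two in $[N_k^3,2N_k^3)$. We take $n_k\ge\max(4,N_{k-1})$ sufficiently large in terms of the earlier stages.

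A \emph{wire} is a line $\Z\times\{y\}\times\{0\}$. For $y<y'$, the \emph{bridge} in column $x$ between wires $y$ and $y'$ is the path
\[
(x,y,0),\ (x,y,1),\ (x,y+1,1),\ \dots,\ (x,y',1),\ (x,y',0)\,.
\]
Let $G_0$ be the wire $y=0$. To form $G_k$, take the translates $G_{k-1}+(0,uN_{k-1},0)$ for $u\in V(\Gamma_k)$, which we call \emph{cables}. For $0\le w<N_{k-1}$, give the wire $y=uN_{k-1}+w$ the name $(u,w)$.

For each edge $uu'$ of color $c$ and each $w$, choose an odd multiple $x$ of $2^k$ in $[cL_k,cL_k+L_k/2]$. We make all these choices distinct, which is possible since $L_k/2^{k+2}\ge N_k$. Join $(u,w)$ to $(u',w)$ by a \emph{level-$k$ bridge} in every column of $x+4L_k\Z$.

Different levels use different columns, so all bridges are disjoint. The graph $G_k$ is connected, has degrees $2$ and $3$, and is invariant under translation by $(4L_k,0,0)$. Let $\bar G_k$ be the finite quotient. In $\bar G_k$, let $R_{u,w}$ be the wire $(u,w)$ together with all bridges that meet it. The wire meets $3L_k/L_j$ bridges of level $j$, each with at most $2N_j$ vertices. Therefore
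\begin{equation}\label{eq:R}
|V(R_{u,w})|\le5L_k\,,\qquad4L_kN_k\le|V(\bar G_k)|\le5L_kN_k\,.
\end{equation}

\subsection{The spectral gap and the rate of escape}

\begin{lemma}\label{lem:gap}
If $n_k$ is large enough, the inverse spectral gap of the walk on $\bar G_k$ is $O(L_k^2)$.
\end{lemma}

\begin{proof}
Write $L=L_k$. Let $f:V(\bar G_k)\to\R$ and $\cE=\sum_{vv'\in E(\bar G_k)}(f(v)-f(v'))^2$. Let $a_{u,w}$ be the mean of $f$ on wire $(u,w)$, let $a_w$ be the mean of $a_{u,w}$ over $u$, and let $o_{u,w}$ be the oscillation of $f$ on $R_{u,w}$. The graphs $R_{u,w}$ are connected, and each edge lies in at most two of them. By Cauchy--Schwarz and \eqref{eq:R},
\[
\sum_{u,w}o_{u,w}^2\le10L\,\cE\,.
\]
If $uu'\in E(\Gamma_k)$, then $R_{u,w}$ meets $R_{u',w}$, so $|a_{u,w}-a_{u',w}|\le o_{u,w}+o_{u',w}$. By \eqref{eq:expander},
\[
\sum_{u,w}(a_{u,w}-a_w)^2\le O(L)\,\cE\,.
\]

Since $G_{k-1}$ is connected and periodic, two wire vertices in the same cable and column are joined by a path whose length is bounded in terms of $G_{k-1}$. The degrees are bounded, so each edge lies on boundedly many of these paths. Summing over columns gives
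\[
4L\sum_{u,w}(a_{u,w}-a_{u,0})^2\le C'\cE\,,
\]
where $C'$ depends only on $G_{k-1}$. Take $n_k$ so large that $L^2\ge C'$. By Jensen's inequality, $n_k\sum_w(a_w-a_0)^2\le L\,\cE$.

The graphs $R_{u,w}$ cover $\bar G_k$, so these estimates give
\[
\sum_v(f(v)-a_0)^2\le15L\sum_{u,w}\bigl(o_{u,w}^2+(a_{u,w}-a_w)^2+(a_w-a_0)^2\bigr)\le O(L^2)\,\cE\,.
\]
As the degrees are at most $3$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:speed}
There are absolute constants $C,c>0$ such that, if $n_k$ is large enough and $t_k=\lceil CL_k^2\log n_k\rceil$, then every vertex $v$ of $G_k$ satisfies $\E_v[d_{G_k}(v,X_{t_k})^2]\ge c\,t_k\log t_k$.
\end{lemma}

\begin{proof}
The graph $\bar G_k$ is bipartite, so its spectrum is symmetric. If $\lambda$ is its spectral gap and $\pi$ its stationary measure, then its $t$-step transition probabilities to a vertex $y$ are at most $2\pi(y)+2e^{-\lambda t}$. Since $\log|V(\bar G_k)|=O(\log n_k)$, Lemma~\ref{lem:gap} shows that for suitable $C$ they are $O(1/|V(\bar G_k)|)$ at time $t_k$.

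Label each vertex of cable $u$ by $u$. Label the interior vertices of a level-$k$ bridge by the smaller of the labels of its ends. By \eqref{eq:R}, the label of $X_{t_k}$ takes any given value with probability $O(1/n_k)$.

Along a path in $G_k$, the label changes only on level-$k$ bridges. Each color class is a matching, so a run of bridges of one color moves the label by distance at most one in $\Gamma_k$. Level-$k$ bridges of different colors are at distance at least $L_k/2$. Thus at most $3^{q+2}$ labels occur in $B^{G_k}_v(qL_k/2)$.

Take $q=\lfloor\frac12\log_3n_k\rfloor$. Then $X_{t_k}$ lies in this ball with probability $O(n_k^{-1/2})\le\frac12$. The mean square displacement is therefore at least $q^2L_k^2/8$. Since $\log t_k=O(\log n_k)$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z3}]
Require also that $n_{k+1}\ge2^kt_k$. Choose a vertex of $\bar G_K$ from the stationary measure, and translate $G_K$ so that a lift of this vertex is the origin. The law of this random subgraph of $\Z^3$ is invariant under recentering at $X_1$.

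Pass to a subsequential limit in law in $\{0,1\}^{E(\Z^3)}$ as $K\to\infty$, and let $G$ be the component of $\rho=0$. One step of the walk depends on finitely many edges, so $(G,\rho)$ is stationary. It is infinite, and it lies in a translate of $\Z^2\times\{0,1\}$.

The proportion of vertices of $\bar G_K$ on level-$j$ bridges is $O(N_j^{-2})$, and balls of radius $t_k$ have $O(t_k^2)$ vertices. For $K\ge k$, the root is therefore within distance $t_k$ of a bridge of level greater than $k$ with probability
\[
O\Bigl(t_k^2\sum_{j>k}N_j^{-2}\Bigr)=O(4^{-k})\,.
\]
Outside this event, its $t_k$-ball is a ball in a copy of $G_k$, and Lemma~\ref{lem:speed} applies. The inequality $\E_\rho[d_G(\rho,X_{t_k})^2]\ge c\,t_k\log t_k$ depends on finitely many edges, so in the limit it also fails with probability $O(4^{-k})$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
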